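\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\ii}{{\rm i}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\pr}{{\rm pr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Elliptic Genus and Unbounded Chern Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The complex elliptic genus is known to be constant on $K$-equivalence
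classes. We construct in each dimension a smooth projective variety such
that the Chern numbers of its iterated classical flops are Zariski dense
in a fiber of the elliptic genus. Hence a Chern number is determined by the
$K$-equivalence class up to finite ambiguity if and only if it comes from
the elliptic genus, and this remains true among rational varieties. No other
Chern number is determined up to finite ambiguity by the derived category.
In dimension at most eleven the Chern numbers which are so determined are
exactly the elliptic ones.
\end{abstract}

\maketitle

\section{Introduction}

The starting point of this paper is the identity
\begin{equation}\label{invariance}
Ell(X)=Ell(X')
\end{equation}
between the complex elliptic genera of two $K$-equivalent smooth projective
varieties. For classical flops it is a theorem of Totaro \cite{Totaro}.
Borisov and Libgober \cite{BL} constructed the elliptic genus of a singular
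variety and obtained \eqref{invariance} for crepant resolutions and for
birational Calabi-Yau manifolds; the general statement is in \cite{Wang},
see also \cite{BL2}. Let us call a Chern number {\em elliptic} if it factors
through $Ell$. In dimension at most four every Chern number is elliptic.
In dimension five the elliptic ones form a subspace of dimension $6$ in a
space of dimension $7$, and in dimension eleven the figures are $27$ and $56$.

Totaro also proved that each non-elliptic Chern number is changed by some
flop of some variety. This leaves open how much the Chern numbers can vary
within one $K$-equivalence class. A minimal model of general type
is $K$-equivalent to finitely many varieties \cite{BCHM}, and the cone
conjecture predicts the same for Calabi-Yau manifolds. Kawamata
\cite{Kawamata} conjectured that every smooth projective variety has finitely
many Fourier-Mukai partners, that is, smooth projective varieties with an
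equivalent derived category. The partners are countable in number \cite{AT}.
Lesieutre \cite{Lesieutre} used flops to show that there can be infinitely
many, but his examples are blowups of $\PP^3$ at eight points and are all
deformation equivalent. In view of these results one could expect the
$K$-equivalence class, or the derived category, to determine all Chern numbers
up to finite ambiguity. The parallel problem for the underlying smooth
manifold was studied by Kotschick \cite{Kotschick} and by Schreieder and
Tasin \cite{ST}. There the bounded Chern numbers do form a larger space than
the invariant ones.

We show that for $K$-equivalence nothing beyond \eqref{invariance} survives.
Our main result, Theorem \ref{density}, says that {\em in every dimension
there is a smooth projective variety $X$ such that the Chern numbers of the
varieties obtained from $X$ by sequences of classical flops satisfy no
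polynomial relation other than the consequences of \eqref{invariance}}.
In particular, {\em a Chern number is bounded on every $K$-equivalence class
if and only if it is elliptic}. Classical flops preserve derived categories,
so a Chern number which is bounded on the Fourier-Mukai partners of every
variety has to be elliptic as well. We prove that {\em in dimension at most
eleven the derived category determines a Chern number up to finite ambiguity
if and only if this number is elliptic}. In higher dimensions we obtain the
``only if'' part, and the ``if'' part only for the coefficients of the twisted
$\chi_y$ genus. We do not prove that the elliptic genus is a derived
invariant; see \cite{Abuaf} for recent work on the related problem for Hodge
numbers.

All our flops come from one classical operation, the exchange of two
consecutive blowups whose centers lie in a common smooth divisor.
Section \ref{prelim} recalls the facts about cobordism and flops on which
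we rely. In Section \ref{blowups} we show that the exchange alters the
cobordism class by an integral of an explicit power series, built out of
$$
\beta(x,y)=\frac1{f(y)}-\frac1{f(x)}+\frac{f(x-y)}{f(x)f(-y)},
$$
where $x/f(x)$ is the characteristic series of the universal genus.
In Section \ref{rational} one of the two centers runs through the sections of
a rational elliptic surface. For each non-elliptic Chern number this gives a
rational variety on whose flops that number is unbounded. As in \cite{Totaro},
\cite{Kotschick} and \cite{ST}, the ring structure of cobordism reduces the
calculation to the Milnor number.

Density is proved in Section \ref{dense}. Here the number of independent
parameters must be at least the dimension of a fiber of the elliptic genus.
They are supplied by the Cremona action on many points of a plane cubic
(cf.~\cite{DO}), applied in a family. The idea of producing infinitely many
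flops from a Cremona action is taken from \cite{Lesieutre}, and the
realization of reflections by flops in families of surfaces goes back to
\cite{BR}. Derived categories are treated in Section \ref{derived}.

\section{Preliminaries}\label{prelim}

Varieties are defined over $\CC$. Unless we say otherwise, they are smooth,
projective and connected; divisors and centers of blowups may be disconnected.
For a vector bundle $H$ we denote by $\PP(H)$ the bundle of its
one-dimensional quotients.

\subsection{Cobordism and the elliptic genus}
Let $\Omega=\bigoplus_n\Omega_n$ be the rational complex cobordism ring,
graded by complex dimension. It is spanned by products of projective spaces.
A {\em Chern number} in dimension $n$ is a linear form on $\Omega_n$. Its
values on varieties have bounded denominators, so it is bounded on a set of
varieties exactly when it takes finitely many values there. We put
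$$
f(x)=x+\sum_{k\geq1}b_kx^{k+1},\qquad Q(x)=\frac{x}{f(x)},\qquad
Q(V)=\prod_iQ(x_i),
$$
where the $x_i$ are the Chern roots of $V$. The formula $[V]=\int_VQ(V)$
identifies $\Omega$ with $\QQ[b_1,b_2,\ldots]$, where $\deg b_k=k$. The
coefficient of $b_n$ in the class of an $n$-fold $V$ is $-s_n(V)$, where
$s_n(V)=\int_V\sum_ix_i^n$ is the Milnor number.

The {\em complex elliptic genus} $Ell$ of Krichever \cite{Krichever} and
H\"ohn \cite{Hohn} has the characteristic series
$$
e^{\kappa x}\,
\frac{\frac{x}{2\pi\ii}\,\theta(\frac{x}{2\pi\ii}-z,\tau)\,\theta'(0,\tau)}
{\theta(-z,\tau)\,\theta(\frac{x}{2\pi\ii},\tau)},
$$
where $\theta$ is the odd Jacobi theta function and $\kappa,z,\tau$ are
parameters. At $\kappa=0$ it is the genus $\widehat{Ell}$ of \cite{BL}.
We denote its kernel by $I=\bigoplus_nI_n\subset\Omega$.

\begin{definition}
A Chern number in dimension $n$ is {\em elliptic} if it vanishes on $I_n$.
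\end{definition}

\begin{theorem}[\cite{Hohn}, \cite{Totaro}]\label{hohn}
The ring $\Omega/I$ is a polynomial ring on four generators, of degrees
$1,2,3,4$. For $n\leq11$ the elliptic Chern numbers in dimension $n$ are
spanned by the Euler characteristics $\chi(X,\Omega^p_X\otimes K_X^{m})$ with
$0\leq p\leq n$ and $m\in\ZZ$.
\end{theorem}

The second assertion compares the elliptic genus with the twisted $\chi_y$
genus; it is also recalled in \cite{Wang2}. The first one shows that $I_n=0$
for $n\leq4$.

\subsection{Flops}
Two varieties are {\em $K$-equivalent} if some variety maps birationally onto
both of them and the two pullbacks of the canonical bundle are isomorphic.

\begin{definition}
Let $X_0$ be a singular projective variety which near each singular point is
analytically the product of a threefold node and a smooth germ. Let
$X\to X_0\leftarrow X'$ be projective resolutions which near each such point
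are induced by the two different small resolutions of the node, and which are
isomorphisms elsewhere. Then $X$ and $X'$ are related by a {\em classical
flop}. Varieties are {\em flop equivalent} if they are connected by a finite
chain of classical flops and isomorphisms.
\end{definition}

Flop equivalent varieties are $K$-equivalent. We will use the following
two results.

\begin{theorem}[\cite{BL}, \cite{BL2}, \cite{Wang}]\label{kinv}
If $X$ and $X'$ are $K$-equivalent, then $[X]-[X']\in I$.
\end{theorem}

\begin{theorem}[\cite{BO}, \cite{VdB}]\label{dinv}
Flop equivalent varieties have equivalent bounded derived categories of
coherent sheaves.
\end{theorem}

\subsection{Polynomials in divisor classes}\label{poly}
The very ample classes on a variety $M$ form a semigroup which spans
$\NS(M)_\QQ$, so they are Zariski dense in this space. Let $v$ be a polynomial
map from $\NS(M)_\QQ$ to a vector space. It follows that the values of $v$ at
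very ample classes have the same linear span as all of its values. By
rescaling the argument one sees that this span contains the values of every
homogeneous component of $v$.

\section{Blowups along a divisor}\label{blowups}

In this section we describe the flops used in the paper and calculate their
effect on the cobordism class. Let $D$ be a smooth divisor on a variety $V$,
and let $\nu\in H^2(D)$ be the first Chern class of its normal bundle. We call
$\nu$ the {\em normal class}.

\begin{definition}
For a smooth divisor $Z$ on $D$, let $V(Z)$ be the blowup of $V$ along $Z$.
The proper transform of $D$ maps isomorphically to $D$, and we identify the
two. Its normal class is $\nu-[Z]$. For smooth divisors $Z_1,\ldots,Z_r$ on
$D$ we define inductively $V(Z_1,\ldots,Z_r)=V(Z_1,\ldots,Z_{r-1})(Z_r)$.
\end{definition}

\begin{lemma}\label{swap}
Suppose that $Z_i$ and $Z_{i+1}$ meet transversally in $D$. Then
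$$
V(Z_1,\ldots,Z_i,Z_{i+1},\ldots,Z_r)\quad\text{and}\quad
V(Z_1,\ldots,Z_{i+1},Z_i,\ldots,Z_r)
$$
are related by a classical flop, or are isomorphic if $Z_i\cap Z_{i+1}$ is
empty. The birational map is an isomorphism near $D$ and is the identity
on $D$.
\end{lemma}

\begin{proof}
Assume first that $r=2$. Let $J_1$, $J_2$ and $J$ be the ideal sheaves in $V$
of $Z_1$, $Z_2$ and $Z_1\cup Z_2$, and let $V_0$ be the blowup of $J$. Away
from $Z_1\cap Z_2$ the varieties $V_0$, $V(Z_1,Z_2)$ and $V(Z_2,Z_1)$ agree.
Near a point of $Z_1\cap Z_2$ we choose coordinates in which
$$
D=\{x=0\},\qquad J_1=(x,u),\qquad J_2=(x,v),\qquad J=(x,uv).
$$
On the chart $x=ux'$ of $V(Z_1)$ the ideal $J$ becomes $u\cdot(x',v)$, and
$(x',v)$ is the ideal of the second center. On the chart $u=xu'$, which
misses $D$, it becomes principal. Therefore $V(Z_1,Z_2)$ is the blowup of
$J_1J$, which is the blowup of $V_0$ in the ideal generated by $J_1$.
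In the same way $V(Z_2,Z_1)$ is the blowup of $V_0$ in the ideal generated by
$J_2$.

The variety $V_0$ has two charts. The chart $x=uvt$ is smooth, contains
$D=\{t=0\}$, and both $J_1$ and $J_2$ become principal on it. The chart
$uv=xs$ is the product of a node and a smooth germ. The blowups of $(x,u)$ and
of $(x,v)$ are its two small resolutions. This settles the case $r=2$.

In general we apply this to $V(Z_1,\ldots,Z_{i-1})$. The remaining centers lie
in $D$, which does not meet the singular locus of $V_0$. So they can be blown
up in $V_0$ and in both of its resolutions at the same time.
\end{proof}

We now turn to cobordism classes. The expression
$$
\beta(x,y)=\frac1{f(y)}-\frac1{f(x)}+\frac{f(x-y)}{f(x)f(-y)}
$$
is a power series, because its simple poles along $x=0$ and along $y=0$
cancel. Its terms of degree $k-1$ have coefficients in $\Omega_k$, and
$\beta(x,x)=0$.

\begin{lemma}\label{defect}
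We have $[V(Z)]-[V]=\int_DQ(D)\,\beta(\nu,\nu-[Z])$.
\end{lemma}

\begin{proof}
This is a case of the blowup calculation in \cite{BL} and \cite{Wang}.
The normal bundle of $Z$ in $V$ has the Chern roots $n_1=[Z]$ and $n_2=\nu$.
Let $e$ be the class of the exceptional divisor. By
\cite[Section 15.4]{Fulton}, the class $Q(V(Z))$ is the pullback of $Q(V)$
multiplied by
$$
Q(e)\,\frac{Q(n_1-e)Q(n_2-e)}{Q(n_1)Q(n_2)}.
$$
This series has the form $1+e\cdot g$, and $e\cdot g$ stands for the
pushforward of $g$ from the exceptional divisor. On that divisor
$\zeta=-e$ satisfies $(\zeta+n_1)(\zeta+n_2)=0$. The pushforward of a series
in $\zeta$ to $Z$ is obtained by dividing by $(\zeta+n_1)(\zeta+n_2)$ and
adding the residues at $\zeta=-n_1$ and $\zeta=-n_2$. Hence $[V(Z)]-[V]$ is the
integral over $Z$ of $Q(Z)$ times the sum of these two residues of
$$
\frac1{f(-\zeta)f(\zeta+n_1)f(\zeta+n_2)}
+\frac{Q(n_1)Q(n_2)}{\zeta(\zeta+n_1)(\zeta+n_2)}.
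$$
The sum is the power series
$$
\frac1{f(n_1)f(n_2-n_1)}+\frac1{f(n_2)f(n_1-n_2)}-\frac1{f(n_1)f(n_2)}.
$$
By adjunction, the pushforward of $Q(Z)$ to $D$ is $Q(D)f(n_1)$. The product
of $f(n_1)$ with the last series is $\beta(n_2,n_2-n_1)$.
\end{proof}

Applying the lemma four times, we get for any smooth divisors $Y$ and $Z$ on
$D$
\begin{equation}\label{flopclass}
[V(Y,Z)]-[V(Z,Y)]=\int_DQ(D)\,\Phi(\nu;[Y],[Z]),
\end{equation}
where
$$
\Phi(x;s,t)=\beta(x,x-s)+\beta(x-s,x-s-t)-\beta(x,x-t)-\beta(x-t,x-s-t).
$$
The series $\Phi$ vanishes at $s=0$ and at $t=0$. We define a series $\Psi$ and
elements $c_k\in\Omega_k$ by
$$
\Psi(x,s)=\frac{\partial\Phi}{\partial t}(x;s,0),\qquad
\Psi(0,s)=\sum_{k\geq3}c_ks^{k-2}.
$$

\begin{lemma}\label{milnor}
The coefficient of $b_k$ in $c_k$ is
$1+(-1)^k-\frac12k(k-3)$. In particular, it is not zero for $k\geq5$.
\end{lemma}

\begin{proof}
The coefficient of the monomial $b_k$ in $\beta(x,y)$ is
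$x^{k-1}-y^{k-1}-(x-y)R(x,y)$, where
$$
R(x,y)=\frac{(x-y)^k-x^k-(-y)^k}{xy}.
$$
The terms $x^{k-1}-y^{k-1}$ cancel in $\Phi$, so the coefficient of $b_k$ in
$\Phi(0;s,t)$ is
$$
-sR(0,-s)-tR(-s,-s-t)+tR(0,-t)+sR(-t,-s-t).
$$
Its derivative at $t=0$ is $-R(-s,-s)-s(R_x+R_y)(0,-s)$, where the subscripts
denote partial derivatives. We have $R(-s,-s)=-(1+(-1)^k)s^{k-2}$. Moreover,
$$
R(x,y)\equiv(-1)^{k-1}ky^{k-2}+(-1)^k\binom k2xy^{k-3}\pmod{x^2},
$$
which gives $(R_x+R_y)(0,-s)=\frac12k(k-3)s^{k-3}$.
\end{proof}

\section{Unbounded Chern numbers of rational varieties}\label{rational}

We will now construct varieties with infinitely many flops, whose classes grow
in a prescribed direction. For a variety $M$ of dimension $n-3$ and
$h\in\NS(M)_\QQ$ we put
\begin{equation}\label{vM}
v_M(h)=\int_MQ(M)\,\frac{\partial\Psi}{\partial s}(0,h)
=\sum_{k\geq3}(k-2)\,c_k\int_MQ(M)\,h^{k-3}\ \in\ \Omega_n.
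\end{equation}

\begin{proposition}\label{progression}
Let $h$ be very ample. There exist a variety $X$ birational to
$\PP^3\times M$ and an element $u\in\Omega_n$ such that for infinitely many
integers $d$ the class $u+d\,v_M(h)$ is represented by a classical flop of $X$.
\end{proposition}

\begin{proof}
Let $\rho:S\to\PP^1$ be the rational elliptic surface defined by a general
pencil of plane cubics, and let $F=-K_S$ be the class of a fiber. There are
countably infinitely many sections $C$ of $\rho$, and each of them is a
$(-1)$-curve. We fix a very ample class $a$ on $S$. Different sections have
different classes, so the degrees $a\cdot C$ are unbounded.

Let $V=S\times\PP^1\times M$, and let $D\cong S\times M$ be the product of the
graph of $\rho$ with $M$. Its normal class is $2F$. Let $Y\subset D$ be a very
general member of a very ample linear system of class $a+h$. By Bertini's
theorem it is smooth and meets every $C\times M$ transversally. We put
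$X=V(Y)$.

For a section $C$, let $S\to S_C$ be its contraction and let
$V_C=S_C\times\PP^1\times M$. Since $\rho$ maps $C$ isomorphically onto
$\PP^1$, the map $S\to S_C\times\PP^1$ is a closed embedding. So $D$ is also a
smooth divisor on $V_C$, and the center of the blowup $V\to V_C$ is
$C\times M\subset D$. In other words $V=V_C(C\times M)$, and the normal class
of $D$ in $V_C$ is $2F+C$. By Lemma \ref{swap}, the variety
$X_C=V_C(Y,C\times M)$ is a classical flop of $X=V_C(C\times M,Y)$. Formula
\eqref{flopclass} gives
$$
[X_C]-[X]=\int_{S\times M}Q(S)Q(M)\,\Phi(2F+C;a+h,C).
$$
Write $\Phi=t\Phi'$, so that $\Phi'(x;s,0)=\Psi(x,s)$. The right hand side is
the integral of $Q(S)Q(M)\Phi'$ over $C\times M$. The classes $c_1(S)$, $2F+C$
and $C$ have degrees $1$, $1$ and $-1$ on $C$. With $d=a\cdot C$ we obtain
$$
[X_C]-[X]=\int_MQ(M)\Bigl(-b_1\Phi'+\frac{\partial\Phi'}{\partial x}
-\frac{\partial\Phi'}{\partial t}+d\,\frac{\partial\Phi'}{\partial s}
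\Bigr)(0;h,0).
$$
The first three terms do not depend on $C$, and the last one is $d\,v_M(h)$.
\end{proof}

\begin{corollary}\label{generators}
The ideal $I$ is generated by $c_5,c_6,\ldots$. The space $I_n$ is spanned by
the elements $v_M(h)$, where $M$ is a product of projective spaces and $h$ is
very ample.
\end{corollary}

\begin{proof}
Let $I'_n$ be the span of these elements. Proposition \ref{progression} and
Theorem \ref{kinv} show that $I'_n\subset I_n$. Let $5\leq k\leq n$, and let
$P$ be a product of projective spaces of dimension $n-k$. Take
$M=\PP^{k-3}\times P$, and let $h$ be the hyperplane class of the first factor.
The component of degree $k-3$ of $v_M$ has the value $(k-2)c_k[P]$ at $h$.
By Subsection \ref{poly}, this element lies in $I'_n$. Thus the ideal
$J=(c_5,c_6,\ldots)$ satisfies $J_n\subset I'_n\subset I_n$.

By Lemma \ref{milnor}, the elements $b_1,\ldots,b_4,c_5,c_6,\ldots$ are
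polynomial generators of $\Omega$. So $\Omega/J$ is a polynomial ring on
generators of degrees $1,2,3,4$. Theorem \ref{hohn} now gives
$\dim J_n=\dim I_n$.
\end{proof}

\begin{theorem}\label{kbounded}
The following conditions on a Chern number $\varphi$ in dimension $n$ are
equivalent.

\noindent 1. It is elliptic.

\noindent 2. It is bounded on every $K$-equivalence class of $n$-folds.

\noindent 3. For every rational $n$-fold $X$, it is bounded on the set of
classical flops of $X$.
\end{theorem}

\begin{proof}
The first condition implies the second by Theorem \ref{kinv}, and the second
implies the third. If $\varphi$ is not elliptic, then Corollary
\ref{generators} provides a product of projective spaces $M$ and a very ample
$h$ with $\varphi(v_M(h))\neq0$. The variety $X$ of Proposition
\ref{progression} is then rational and violates the third condition.
\end{proof}

\begin{remark}
The smallest example has dimension five. Let $M=\PP^2$ and let $h$ be the class
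of a line, so that $X$ is a blowup of $S\times\PP^1\times\PP^2$ along a smooth
threefold. Since $c_3$ and $c_4$ are decomposable and $s_5(c_5)=5$, we get
$$
s_5(X_C)={\rm const}+15\,(a\cdot C).
$$
\end{remark}

\section{Density in a fiber of the elliptic genus}\label{dense}

The variety of the previous section depends on the Chern number, and the
classes of the flops $X_C$ lie on a line. This section is devoted to the
following much stronger statement.

\begin{theorem}\label{density}
For every $n$ there is a smooth connected projective $n$-fold $X$ such that
the set
$$
\{\,[X']-[X]\ :\ X'\text{ is flop equivalent to }X\,\}
$$
is Zariski dense in $I_n$.
\end{theorem}

We may assume that $n\geq5$. The variety $X$ will be a blowup of a product
$T\times M$, where the threefold $T$ has many flops and $M$ has many divisors.
We construct the two factors in turn, beginning with $T$.

Let $E$ be an elliptic curve, let $A=E\times E$, and let $\pr:A\to E$ be the
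first projection. We identify a morphism $p:E\to E$ with its graph, which is a
section of $\pr$. Sums of morphisms are taken in the group law of $E$, and
$\langle p\rangle$ denotes the graph as a divisor. For a morphism $\ell$ we
consider the line bundle $\cL=\cO_A(2\langle0\rangle+\langle\ell\rangle)$. Up to
a pullback by $\pr$, every line bundle of degree three on the fibers has this
form. The surface $A$ is a smooth divisor on the $\PP^2$-bundle
$\PP(\pr_*\cL)$, where it is a family of plane cubics. We define the threefold
$$
T(\ell;p_1,\ldots,p_N)=\PP(\pr_*\cL)(p_1,\ldots,p_N).
$$

Let $W_N\subset GL_{N+1}(\ZZ)$ be the group generated by the permutations of
$p_1,\ldots,p_N$ and by the Cremona substitution
\begin{equation}\label{cremona}
\ell'=\ell+\alpha,\qquad p_i'=p_i+\alpha\ \ (i\leq3),\qquad
p_i'=p_i\ \ (i>3),
\end{equation}
where $\alpha=\ell-p_1-p_2-p_3$. We call a tuple $(\ell;p_1,\ldots,p_N)$
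{\em admissible} if its entries are linearly independent over $\ZZ$ and each of
them has the form $b\mapsto kb+c$ with $k\in\ZZ$ and $c\in E$. The integer $k$
is the {\em slope} of the entry. The group $W_N$ preserves admissibility.

\begin{lemma}\label{weyl}
Admissible tuples in one orbit of $W_N$ define flop equivalent threefolds.
The flops and isomorphisms which connect them can be chosen to be isomorphisms
near $A$ and the identity on $A$.
\end{lemma}

\begin{proof}
Two different sections of the form $b\mapsto kb+c$ are disjoint or meet
transversally. So Lemma \ref{swap} takes care of the permutations, and it
remains to treat \eqref{cremona}.

For a morphism $a:E\to E$, put $\cA=\cO_A(\langle0\rangle+\langle a\rangle)$ and
$B=\PP(\pr_*\cA)$. Then $\cA$ defines a flat double cover $\phi:A\to B$, whose
involution sends a section $p$ to $a-p$. For a line bundle $\cM$ on $A$, let
$R(a,\cM)$ be the $\PP^1$-bundle $\PP(\phi_*\cM)$ over $B$. The surjection
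$\phi^*\phi_*\cM\to\cM$ embeds $A$ in it as a divisor. Nothing changes if
$\cM$ is twisted by a pullback from $B$, for example by $\cA$. We claim that
for every section $p$ there are isomorphisms
\begin{align}
\PP(\pr_*\cL)(p)&\cong R(\ell-p,\cL),\label{projection}\\
R(a,\cM)(p)&\cong R(a,\cM(-\langle p\rangle))(a-p),\label{elementary}
\end{align}
which are the identity on $A$.

For \eqref{projection} we may take $\cA=\cL(-\langle p\rangle)$. Let $H$ and
$H'$ be the pullbacks to $B$ of $\pr_*\cL$ and of its subbundle $\pr_*\cA$, and
let $K$ be the kernel of $H'\to\cO_B(1)$. Projection from $p$ identifies the
left hand side with $\PP(H/K)$. The natural map $H\to\phi_*\cL$ vanishes on
$K$. It is surjective, because $\cL$ is very ample on the fibers of $\pr$. Both
$H/K$ and $\phi_*\cL$ have rank two, so they are isomorphic.

For \eqref{elementary} note that $\phi$ maps $\langle p\rangle$ isomorphically
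onto a divisor $\Gamma\subset B$, and that
$\phi^*\Gamma=\langle p\rangle+\langle a-p\rangle$. The bundle
$G'=\phi_*\cM(-\langle p\rangle)$ is the kernel of the surjection of
$G=\phi_*\cM$ onto the line bundle $\cM|_{\langle p\rangle}$ on $\Gamma$. By the
description of elementary transformations \cite{Maruyama}, the blowup of
$\PP(G)$ along the section over $\Gamma$ given by $G/G'$ is the blowup of
$\PP(G')$ along the section given by $G'/G(-\Gamma)$. The first center is
$\langle p\rangle$. The sheaf $G'/G(-\Gamma)$ is the restriction of
$\cM(-\langle p\rangle)$ to $\langle a-p\rangle$, so the second center is
$\langle a-p\rangle$. Both isomorphisms are the identity on a dense open subset
of $A$, hence on $A$. The claim is proved.

Now let $a=\ell-p_1$, $\cM=\cL(-\langle p_2\rangle)$ and
$\cM'=\cM(-\langle p_3\rangle)$. We have
\begin{align*}
T(\ell;p_1,p_2,p_3,\ldots)&\cong R(a,\cL)(p_2,p_3,\ldots)
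\cong R(a,\cM)(a-p_2,p_3,\ldots),\\
R(a,\cM)(p_3,a-p_2,\ldots)&\cong R(a,\cM')(a-p_3,a-p_2,\ldots).
\end{align*}
The sections $a-p_2$ and $p_3$ differ by $\alpha\neq0$. So Lemma \ref{swap}
connects the end of the first line with the beginning of the second. The bundle
$\cM'\otimes\cA$ has degree three on the fibers and corresponds to
$\ell'=2\ell-p_1-p_2-p_3$. We also have $a=\ell'-p_1'$, $a-p_3=p_2'$ and
$a-p_2=p_3'$. By \eqref{projection}, the last variety is
$T(\ell';p_1',p_2',p_3',\ldots)$.
\end{proof}

Let ${\mathbf p}_0=({\rm id};p_1,\ldots,p_N)$, where the $p_i$ are constant maps
to points of $E$ which are linearly independent over $\ZZ$. This is an
admissible tuple with the slopes $(1;0,\ldots,0)$.

\begin{lemma}\label{slopes}
Let $N=9r$. The vectors formed by the slopes of the last $r$ entries of the
tuples in $W_N{\mathbf p}_0$ are Zariski dense in $\QQ^r$.
\end{lemma}

\begin{proof}
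The group acts on the vectors of slopes $(d;m_1,\ldots,m_N)$ by the same
formulas. Let first $N=9$. The equations $d^2-\sum m_i^2=1$ and
$3d-\sum m_i=3$ hold on the orbit of $(1;0,\ldots,0)$. The first one shows that
$d\neq0$. By the second one, the sum of the three smallest $m_i$ is at most
$d-1$, so the Cremona substitution in these three entries increases $d$.
Therefore $d$ and $\sum m_i$ are unbounded on the orbit, and by symmetry so is
$m_9$. Let $\Sigma$ be the set of pairs $(d,m_9)$ which occur.

For $N=9r$ we divide the entries into $r$ blocks of nine and apply an element
of $W_9$ to $d$ and the first block, then another one to $d$ and the second
block, and so on. Each block is zero until it is used and does not change
afterwards. By linearity, for any $(d^{(i)},m^{(i)})\in\Sigma$ we can make the
last entries of the blocks equal to
$$
m^{(1)},\quad d^{(1)}m^{(2)},\quad\ldots,\quad d^{(1)}\cdots d^{(r-1)}m^{(r)}.
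$$
After the first $i-1$ pairs are chosen, the $i$-th of these numbers still takes
infinitely many values. By induction on $r$, no nonzero polynomial vanishes on
all such vectors. A permutation moves these entries to the last $r$ places.
\end{proof}

Next we construct the second factor.

\begin{lemma}\label{factor}
There is a variety $M$ of dimension $m=n-3$ such that the span of the elements
$v_M(h)$, $h\in\NS(M)_\QQ$, contains $I_n$.
\end{lemma}

\begin{proof}
In view of \eqref{vM}, Subsection \ref{poly} and Corollary \ref{generators}, it
is enough to find $M$ such that for each $j$ with $2\leq j\leq m$ the classes
$\int_MQ(M)h^j$ span $\Omega_{m-j}$.

Let $P$ be a product of projective spaces of dimension $m-j$, let $L$ be a very
ample line bundle on it, and consider $M'=\PP(\cO\oplus L^{\oplus j})$. The
section $P'=\PP(\cO)$ is the transversal intersection of the zero loci of the
$j$ maps $L\to\cO(1)$, and $\cO(1)$ is trivial on it. So
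$h'=c_1(\cO(1)\otimes L^{-1})$ satisfies
\begin{equation}\label{local}
(h')^j=[P'],\qquad\int_{M'}Q(M')(h')^j=\int_PQ(P)\,Q(-c_1(L))^j.
\end{equation}
If $L$ is replaced by $L^e$, the last integral becomes a polynomial in $e$ of
degree at most $m$ with the constant term $[P]$. Hence $[P]$ is a linear
combination of its values at $e=1,\ldots,m+1$. The bundle $\cO(1)$ maps $M'$
birationally onto a cone and contracts $P'$ to the vertex. Composing with a
general linear projection, we get a generically finite surjection
$M'\to\PP^m$ which sends $P'$ to a point.

Varying $j$, $P$ and $e$, we obtain a finite list of varieties $M_\lambda$ with
integers $j_\lambda$, classes $h_\lambda$, subvarieties $P_\lambda$ and maps
$\mu_\lambda:M_\lambda\to\PP^m$. The classes \eqref{local} of this list span
all the spaces $\Omega_{m-j}$ in question. We compose the maps $\mu_\lambda$
with general automorphisms of $\PP^m$. By Kleiman's transversality theorem
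\cite{Kleiman}, the fiber product of all $M_\lambda$ over $\PP^m$ is then smooth
of pure dimension $m$. Moreover, for $\lambda'\neq\lambda$ the map
$\mu_{\lambda'}$ is finite and \'etale over a neighborhood of the point
$\mu_\lambda(P_\lambda)$.

Let $M$ be a connected component of the fiber product which dominates $\PP^m$.
Each projection $M\to M_\lambda$ is surjective. Over a neighborhood of
$P_\lambda$ it is finite and \'etale, of some degree $\delta_\lambda>0$. If $h$
is the pullback of $h_\lambda$, then $h^{j_\lambda}$ is the class of the
preimage of $P_\lambda$, and along this preimage the tangent bundle of $M$ is
pulled back from $M_\lambda$. Therefore
$$
\int_MQ(M)\,h^{j_\lambda}
=\delta_\lambda\int_{M_\lambda}Q(M_\lambda)\,h_\lambda^{j_\lambda},
$$
and $M$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
Take $M$ as in Lemma \ref{factor} and put $D=A\times M$. Then $Q(D)=Q(M)$.
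The class in $H^2(A,\QQ)$ of a section of slope $k$ is the pullback of the class
of a point under $(b,e)\mapsto e-kb$. So it is a quadratic polynomial
$\gamma(k)$ in $k$, and
\begin{equation}\label{graphs}
\gamma(k)\gamma(l)=(k-l)^2\,[{\rm pt}].
\end{equation}
Let $\eta\in\NS(A)_\QQ$ be the coefficient of $k$ in $\gamma(k)$. Comparing the
coefficients of $kl$ in \eqref{graphs}, we get $\eta^2=-2[{\rm pt}]$. Consider
the polynomial map
$$
g:\NS(D)_\QQ\times\NS(D)_\QQ\to\Omega_n,\qquad
g(x,y)=\int_DQ(D)\,\eta\,\Psi(x,y).
$$
For $h\in\NS(M)_\QQ$ we have $g(0,\eta+h)=-2v_M(h)$. Hence the span $U$ of the
values of $g$ contains $I_n$.

Put $r=2\dim\Omega_n$, $N=9r$ and $T_0=T({\mathbf p}_0)$. Let $\nu_0$ be the
normal class of $D$ in $T_0\times M$. We claim that there are very ample
classes $y_1,\ldots,y_r$ on $D$ such that, with
$\nu_j=\nu_0-y_1-\cdots-y_j$,
\begin{equation}\label{spanning}
\text{the elements }g(\nu_{j-1},y_j),\ 1\leq j\leq r,\text{ span }U.
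\end{equation}
We choose them two at a time. Suppose that $y_1,\ldots,y_{2i}$ are chosen. The
pairs $(\nu_{2i}-y',y'')$ with $y'$ and $y''$ very ample are Zariski dense in
$\NS(D)_\QQ\times\NS(D)_\QQ$, so the values of $g$ at these pairs span $U$.
Unless the elements found so far already span $U$, we can therefore choose
$y_{2i+1}=y'$ and $y_{2i+2}=y''$ so that $g(\nu_{2i+1},y_{2i+2})$ enlarges their
span. This proves the claim.

Let $Y_j\subset D$ be a very general member of a very ample linear system of
class $y_j$. It is smooth and transversal to $\langle p\rangle\times M$ for each
of the countably many entries $p$ of the tuples in $W_N{\mathbf p}_0$. We define
$$
X=(T_0\times M)(Y_1,\ldots,Y_r).
$$

Let $T$ be the threefold of a tuple in $W_N{\mathbf p}_0$. The flops of Lemma
\ref{weyl} do not affect a neighborhood of $A$. So $(T\times M)(Y_1,\ldots,Y_r)$
is flop equivalent to $X$, and the normal class of $D$ in $T\times M$ is again
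$\nu_0$. We also have $[T]=[T_0]$, because $I_3=0$. Lemma \ref{defect} now
shows that the class of $(T\times M)(Y_1,\ldots,Y_r)$ equals $[X]$.

Let $k_1,\ldots,k_r$ be the slopes of the last $r$ entries of the tuple, and let
$Z_1,\ldots,Z_r\subset D$ be the products of these sections with $M$. Then
$T\times M=V(Z_1,\ldots,Z_r)$, where $V$ is obtained by performing only the
first $N-r$ blowups. In the sequence $Z_1,\ldots,Z_r,Y_1,\ldots,Y_r$ we move
$Z_r$ past $Y_1,\ldots,Y_r$, then $Z_{r-1}$ past $Y_1,\ldots,Y_{r-1}$, and so
on. By Lemma \ref{swap}, the resulting variety
$$
X'=V(Y_1,Z_1,Y_2,Z_2,\ldots,Y_r,Z_r)
$$
is flop equivalent to $X$. When $Z_i$ is exchanged with $Y_j$, the centers which
precede both of them are $Z_1,\ldots,Z_{i-1}$ and $Y_1,\ldots,Y_{j-1}$. So the
normal class in \eqref{flopclass} is $\nu_{j-1}+\sum_{l\geq i}\gamma(k_l)$.
Since $\gamma(k_i)^2=0$, we find that $[X']-[X]=G(k_1,\ldots,k_r)$, where
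$$
G(k_1,\ldots,k_r)=\sum_{1\leq j\leq i\leq r}\int_DQ(D)\,\gamma(k_i)\,
\Psi\Bigl(\nu_{j-1}+\sum_{l\geq i}\gamma(k_l),\,y_j\Bigr).
$$

This is a polynomial map $G:\QQ^r\to\Omega_n$ which does not depend on the
tuple. By Theorem \ref{kinv} it sends the Zariski dense set of Lemma
\ref{slopes} into $I_n$, so it takes all its values in $I_n$. By
\eqref{graphs}, omitting $\sum_{l\geq i}\gamma(k_l)$ from the argument of $\Psi$
changes $G$ only by terms which vanish to the second order at the origin. Hence
$$
\frac{\partial G}{\partial k_i}(0)=\sum_{j\leq i}g(\nu_{j-1},y_j).
$$
By \eqref{spanning}, these vectors span $U\supset I_n$. Thus the differential of
$G:\QQ^r\to I_n$ at the origin is surjective, and $G$ is dominant. A dominant
map sends a Zariski dense set to a Zariski dense set, so the theorem follows
from Lemma \ref{slopes}.
\end{proof}

\begin{remark}
All varieties constructed above are uniruled. Some restriction of this kind is
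to be expected. A variety with nef and big canonical class is $K$-equivalent to
finitely many others \cite{BCHM}, and a Calabi-Yau example would contradict the
cone conjecture.
\end{remark}

\section{Chern numbers and derived categories}\label{derived}

Let us call a Chern number in dimension $n$ {\em derived bounded} if for every
$n$-fold $X$ it takes finitely many values on the Fourier-Mukai partners of $X$.
Recall that these partners also have dimension $n$.

\begin{theorem}\label{dbounded}
1. For every $n$ there is an $n$-fold on whose Fourier-Mukai partners all
non-elliptic Chern numbers are unbounded. In particular, every derived bounded
Chern number is elliptic.

\noindent 2. The Chern numbers $\chi(X,\Omega^p_X\otimes K_X^m)$ are derived
bounded in every dimension.

\noindent 3. In dimension $n\leq11$ a Chern number is derived bounded if and
only if it is elliptic.
\end{theorem}

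\begin{proof}
Let $X$ be the variety of Theorem \ref{density}. By Theorem \ref{dinv}, the
varieties flop equivalent to it are among its partners. A linear form which
takes finitely many values on a Zariski dense subset of $I_n$ vanishes on $I_n$.
This proves the first part.

By a theorem of Orlov \cite{Orlov}, see also \cite[Section 6.1]{Huybrechts}, for
all integers $i$ and $l$ the vector space
$$
{\rm Ext}^i_{X\times X}(\Delta_*\cO_X,\Delta_*K_X^l)\cong
\bigoplus_{a+b=i}H^b(X,\Lambda^aT_X\otimes K_X^l)
$$
depends up to isomorphism only on the derived category of $X$. Here $\Delta$ is
the diagonal embedding. We have
$\Omega_X^p\otimes K_X^m\cong\Lambda^{n-p}T_X\otimes K_X^{m+1}$. So the absolute
value of $\chi(X,\Omega^p_X\otimes K_X^m)$ is at most the sum over $i$ of the
dimensions of these spaces for $l=m+1$. This gives the second part. The third
follows from the first two and Theorem \ref{hohn}.
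\end{proof}

\begin{remark}
Chern numbers are deformation invariants. By Theorems \ref{kbounded} and
\ref{dinv}, in each dimension $n\geq5$ there is thus a rational variety whose
Fourier-Mukai partners do not fit into finitely many deformation families, or
even into finitely many cobordism classes.
\end{remark}

From dimension twelve on, the elliptic genus carries more information than the
twisted $\chi_y$ genus, and our argument does not bound the additional Chern
numbers. We expect the following, which we are unable to prove.

\begin{conjecture}
Every elliptic Chern number is derived bounded.
\end{conjecture}

\end{document}
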